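\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}\def\C{{\mathbb C}}\def\P{{\mathbb P}}\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\Fbar{{\overline{\mathbb F}}}
\def\bfh{{\mathbf h}}\def\bfk{{\mathbf k}}
\def\calS{{\mathcal S}}\def\calE{{\mathcal E}}\def\calM{{\mathcal M}}
\def\calU{{\mathcal U}}\def\calY{{\mathcal Y}}\def\grb{{\mathfrak b}}
\def\eps{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\meas}{meas}

\begin{document}
\title[Biprojective hypersurfaces with factors of unequal dimension]{Manin's conjecture for biprojective hypersurfaces with factors of unequal dimension}
\author{Claude}
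\date{Autonomous unpublished manuscript}

\begin{abstract}
We count rational points of bounded anticanonical height on complete intersections of bidegree $(d_1,d_2)$ in $\P^{n_1-1}\times\P^{n_2-1}$, where $d_1,d_2\ge2$. For smooth hypersurfaces we prove the conjecture of Manin and Peyre as soon as $n_i\ge C\min\{d_1,d_2\}2^{d_i}$ for $i=1,2$, with an absolute constant $C$. Schindler's theorem requires both $n_i$ to exceed $3d_1d_22^{d_1+d_2}$. In particular, the number of variables needed in one factor is bounded in terms of the degree in that factor alone. We prove the same for smooth complete intersections of fixed codimension.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the number of variables that the circle method needs in order to count rational points on a complete intersection in biprojective space. We show that, for smooth varieties, the dimension of each factor only has to be large in terms of the degree of the equations in that factor.

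We begin with some notation. Let $F=(F_1,\dots,F_R)$ be a system of bihomogeneous forms with integer coefficients in $x=(x_1,\dots,x_{n_1})$ and $y=(y_1,\dots,y_{n_2})$. Their common bidegree is $(d_1,d_2)$, and we order the factors so that
\[
2\le d_1\le d_2 .
\]
Let $X\subset\P_\Q^{n_1-1}\times\P_\Q^{n_2-1}$ be their zero set. We call $X$ smooth if the Jacobian matrix of $F$ has rank $R$ at every point of $X$. Put $\nu_i=n_i-Rd_i$. The anticanonical height of a point given by primitive integer vectors is $H(x;y)=|x|^{\nu_1}|y|^{\nu_2}$, where $|\cdot|$ is the maximum norm. For an open subset $U\subset X$, let $N_{U,H}(P)$ count the points of $U(\Q)$ of height at most $P$. We seek the formula
\begin{equation}\label{main}
N_{U,H}(P)=\frac{\sigma}{4\zeta(\nu_1)\zeta(\nu_2)}P\log P+C_1P+O(P^{1-\delta})
\end{equation}
with some $C_1\in\R$ and $\delta>0$. Here $\sigma$ is the product of the singular series of $F$ and its singular integral for the box $[-1,1]^{n_1+n_2}$.

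Let $V_1^*$ and $V_2^*$ be the subsets of $\A_\C^{n_1+n_2}$ on which the matrices $(\partial F_i/\partial x_l)$ and $(\partial F_i/\partial y_l)$, respectively, have rank less than $R$. Put
\[
B=n_1+n_2-\max\{\dim V_1^*,\dim V_2^*\},
\]
so that $B\le\min\{n_1,n_2\}$. Schindler \cite[Theorem 1.1]{Sch} proved \eqref{main}, for a suitable $U$, when
\begin{equation}\label{old}
B>3R^3d_1d_22^{d_1+d_2}.
\end{equation}
This should be compared with Birch's theorem \cite{Bir} on $R$ forms of degree $d$, in which the codimension of the analogous locus has to exceed
\[
\grb(d)=R(R+1)(d-1)2^{d-1}.
\]
Our first result asks for little more than that the fibres of the two projections lie in Birch's range.

\begin{theorem}\label{thmA}
For every $R\ge1$ and $\eta>0$ there is a constant $C=C(R,\eta)$ with the following property. If $X$ is smooth and
\[
\min\{n_1,n_2\}\ge Cd_12^{d_1},\qquad n_2\ge(1+\eta)\grb(d_2),
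\]
then \eqref{main} holds for a dense Zariski-open subset $U\subset X$.
\end{theorem}

For systems that may be singular we have an explicit replacement for \eqref{old}. Put
\[
E=R(d_1+d_2-1)+d_1-1.
\]

\begin{theorem}\label{thmB}
Suppose that
\begin{equation}\label{new}
B>R(R+1)\bigl(d_22^{d_2-1}+E2^{d_1-1}\bigr).
\end{equation}
Then \eqref{main} holds for a dense Zariski-open subset $U\subset X$.
\end{theorem}

The right side of \eqref{new} is at most $4R^3d_22^{d_2}$, so this improves on \eqref{old} in every bidegree. As in \cite{Sch}, the set $U$ is obtained by deleting those fibres of the two projections that are too singular.

Now let $X$ be a smooth hypersurface, with $\dim X\ge3$ and $n_i>d_i$. It is a Fano variety of Picard rank two. When rational points are dense, Manin's conjecture \cite{FMT} predicts $N_{U,H}(P)\sim cP\log P$, and Peyre \cite{Pey} has predicted the constant. Schindler \cite[Theorem 1.2]{Sch}, building on \cite{SchBi}, confirmed this for $\min\{n_1,n_2\}>1+3d_1d_22^{d_1+d_2}$, and Mignot \cite{Mig} carried her method over to certain toric varieties. Fewer variables suffice in special cases. We mention the work of Blomer and Br\"udern \cite{BB} on diagonal equations, of Browning and Hu \cite{BH} on bidegree $(2,2)$, and of Browning and Heath-Brown \cite{BHB} on a quadric bundle. Hochfilzer \cite{Hoc} counts solutions in boxes for systems of bidegree $(1,1)$ and $(2,1)$. Recent upper bounds in small dimension are due to Browning and Verzobio \cite{BV}.

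For a single form of degree $d$, Diao and Wurzinger \cite{DW} have recently lowered Birch's threshold to $2^{d+1}-3$. By combining their method with ours we go below Birch's range in the factor of larger degree.

\begin{theorem}\label{thmC}
There is an absolute constant $C$ with the following property. Let $X$ be a smooth hypersurface of bidegree $(d_1,d_2)$, where $2\le d_1\le d_2$. Suppose that either
\begin{enumerate}
\item[(i)] $n_1\ge Cd_12^{d_1}$ and $n_2\ge Cd_12^{d_2}$, or
\item[(ii)] $\min\{n_1,n_2\}\ge Cd_22^{d_1}$ and $n_2\ge C2^{d_2}$.
\end{enumerate}
Then \eqref{main} holds for a dense Zariski-open subset $U\subset X$, and its leading constant is Peyre's.
\end{theorem}

In bidegree $(2,d)$, for example, one may take $n_1$ to be an absolute constant and $n_2$ of order $2^d$. If $n_1=n_2$ and $d_2-d_1\ge\log_2d_2$, then $C2^{d_2}$ variables suffice.

Formula \eqref{main} contains an almost sharp upper bound for the points of $U$ on every fibre. The natural target, given \cite{DW}, is therefore the condition $n_i\ge C2^{d_i}$. We fall short of it by a factor of at most $\min\{d_1,d_2\}$, which we have not been able to remove. We have not tried to optimise the constants $C$.

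The main new ingredient is a Weyl inequality that does not cost $2^{d_1+d_2}$. In its simplest form we difference only in $x$ and treat $y$ by a determinant argument, in the spirit of Bombieri and Pila \cite{BomP} and Coppersmith \cite{Cop}. This needs $n_1\gg d_22^{d_1}$. For smaller $n_1$ we also difference in $y$, but stop early. Here we use the $q$-analogue of van der Corput's method \cite{HB}, with shifts of geometrically increasing length as in Browning and Prendiville \cite{BP}, and in the dilated form of \cite{DW}. The removal of singular fibres, the comparison of two asymptotic formulas in section 8, and the hyperbola method are taken from \cite{Sch} and \cite{BB}.

The paper is organised as follows. Section 2 contains the geometry and section 3 identifies the leading constant. In section 4 we state our analytic results and deduce the three theorems from them. Sections 5 to 7 deal with exponential sums. Section 8 applies the circle method, and section 9 passes to the anticanonical height.

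We write $e(t)=e^{2\pi it}$, and $\|\cdot\|$ for the distance to the nearest integer vector. Implied constants may depend on $F$ and on fixed parameters such as $\eps$ and $\delta$. For a tuple of vectors $\bfh=(h_1,\dots,h_j)$ we write $\partial_\bfh=(h_1\cdot\nabla)\cdots(h_j\cdot\nabla)$. When applied to $F$, the operator $\partial_\bfh$ acts on $x$ and $\partial_\bfk$ acts on $y$.

\section{Geometric preliminaries}

A \emph{cone} is a non-empty closed subset of affine space that is stable under scaling. We use three standard facts without comment. Codimension is subadditive for intersections of cones, so it cannot increase on passing to a linear subspace. In an algebraic family of cones the dimension is upper semicontinuous. Finally, over any field, a closed set of dimension $r$ and bounded degree has $O(N^r)$ points whose coordinates lie in a given set of size $N$. All closed sets below vary in finitely many algebraic families over $\Z$, so their degrees are bounded.

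Let $f$ be a form of degree $d\ge2$, in characteristic zero or greater than $d$. Its \emph{rank} is $\rk f=\codim\{\nabla f=0\}$. For an integral form, $\rk_pf$ is the rank modulo $p$. Rank is subadditive and does not increase under linear substitutions. For $j\le d-1$, intersecting with the diagonal $h_1=\dots=h_j=z$ gives
\begin{equation}\label{diag}
\codim\{(\bfh,z):\nabla\partial_\bfh f(z)=0\}\ge\rk f .
\end{equation}
For $j\le d-2$ it follows that
\begin{equation}\label{drop}
\codim\{\bfh:\rk\partial_\bfh f\le r\}\ge\rk f-r .
\end{equation}

\begin{lemma}\label{slice}
Let $\Omega\subset(\A_\C^n)^j$ be closed, of bounded degree, and stable under scaling each of the $j$ blocks. Let $1\le r_i\le n$ and $\sum(r_i-1)<\codim\Omega$. Then there are lattices $L_i\subset\Z^n$ of rank $r_i$, with bases of size $O(1)$, such that $\Omega$ does not meet $\prod_i(\C L_i\setminus\{0\})$.
\end{lemma}

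\begin{proof}
Consider tuples of $n\times r_i$ matrices $M_i$. For fixed $(u_i)\in\prod\P^{r_i-1}$, the condition $(M_iu_i)_i\in\Omega$ has codimension $\codim\Omega$. Hence the tuples for which it holds for some $(u_i)$, or for which some $M_i$ is not injective, form a proper closed subset of bounded degree. This subset misses an integer point of size $O(1)$.
\end{proof}

\begin{lemma}\label{smooth}
Let $X$ be smooth. Then the parts of $V_1^*$ and $V_2^*$ on which $x\ne0$ and $y\ne0$ have dimension at most $n_2+2R$ and $n_1+2R$, respectively. The same holds over $\Fbar_p$ for all large $p$.
\end{lemma}

\begin{proof}
We adapt \cite[Lemma 2.2]{Sch}. In $\P^{R-1}\times\P^{n_1-1}\times\P^{n_2-1}$, let $\Sigma_1$ be given by $\nabla_x(\beta\cdot F)=0$, and let $\Sigma_0\subset\Sigma_1$ be given by $\nabla_y(\beta\cdot F)=0$. The image of $\Sigma_0$ in biprojective space misses $X$, which is an intersection of $R$ ample divisors. So this image has dimension less than $R$, and $\dim\Sigma_0\le2R-2$. The $n_2$ equations of $\Sigma_0$ in $\Sigma_1$ are sections of an ample bundle, whence $\dim\Sigma_1\le n_2+2R-2$. Passing to affine cones gives the first bound, and the second is symmetric. The argument works over any algebraically closed field over which $X$ is smooth.
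\end{proof}

In particular, for smooth $X$ and over any of these fields,
\begin{equation}\label{unif}
\rk\bigl(\beta\cdot F(x;\cdot)\bigr)\ge n_2-n_1-2R\qquad(\beta\ne0,\ x\ne0).
\end{equation}

Let $V_{1,y}^*\subset\A^{n_1}$ and $V_{2,x}^*\subset\A^{n_2}$ be the fibres of $V_1^*$ and $V_2^*$. For real numbers $0<\rho_i\le n_i$ we define the cones
\[
Z_1=\{x:\dim V_{2,x}^*>n_2-\rho_2\},\qquad Z_2=\{y:\dim V_{1,y}^*>n_1-\rho_1\}.
\]
They are defined over $\Q$. We take $U$ to be the part of $X$ on which $x\notin Z_1$ and $y\notin Z_2$. It is dense if both cones have codimension greater than $R$. Counting dimensions gives
\begin{equation}\label{codimZ}
\codim Z_1>B-\rho_2,\qquad\codim Z_2>B-\rho_1,
\end{equation}
and for smooth $X$, by Lemma \ref{smooth},
\begin{equation}\label{codimZs}
\codim Z_1\ge\min\{n_1,n_2-2R-\rho_2\},\qquad\codim Z_2\ge\min\{n_2,n_1-2R-\rho_1\}.
\end{equation}
We shall need the density of $Z_2$ among the integer vectors of size $P$ to be at most a large power of $P^{-d_2}$. When $n_1$ is small, \eqref{codimZs} does not give this, and we use a sieve.

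\begin{lemma}\label{sparse}
Let $X$ be smooth and let $A$ be a positive integer. Suppose that $d_2\ge16$, that $40A+4R\le n_1\le2^{d_2/4}$ and $n_2\ge2^{d_2+1}$, and take $\rho_1=n_1/2$. Then $Z_2$ has $O(P^{n_2-Ad_2})$ integer points with $|y|\le P$.
\end{lemma}

\begin{proof}
Put $\kappa=20A$ and $J=\lfloor d_2/4\rfloor$. For $0\le j\le J$ and $\omega\in\{0,1\}^j$ let $\pi_\omega(y,\bfk)=y+\sum_i\omega_ik_i$, and let $Z^{[j]}=\bigcap_\omega\pi_\omega^{-1}(Z_2)$. We first prove that
\begin{equation}\label{cubes}
\codim Z^{[j]}\ge2^j\kappa .
\end{equation}

Let $\mathcal C(\beta,y)$ be the cone of all $x$ with $F(x;y)=0$ and $\nabla_x(\beta\cdot F)(x;y)=0$. If $y\in Z_2$, then $\dim\mathcal C(\beta,y)\ge n_1/2-2R\ge\kappa$ for some $\beta\ne0$.

Let $y$ be a general point of an irreducible variety $\calY'\subset\A^{n_2}$. We claim that $\nabla_y(\beta\cdot F)(x;y)$ annihilates $T_y\calY'$ for all $\beta$ and all $x\in\mathcal C(\beta,y)$. Indeed, on the variety of triples $(\beta,x,y)$ with $y\in\calY'$ and $x\in\mathcal C(\beta,y)$, the function $\beta\cdot F$ vanishes and has differential $\nabla_y(\beta\cdot F)\cdot dy$. Generic smoothness gives the claim on a dense subset of each component that dominates $\calY'$. By continuity it holds at all points of that component over smooth points of $\calY'$. A general $y$ avoids the images of the other components.

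Now let $w$ be a general point of a component $\calY$ of $Z^{[j]}$, and suppose that $\codim\calY<2^j\kappa$. Choose $\beta_\omega\ne0$ such that $\mathcal C_\omega=\mathcal C(\beta_\omega,\pi_\omega w)$ has dimension at least $\kappa$. For $(x_\omega)\in\prod\mathcal C_\omega$ consider the form
\[
\Phi(y,\bfk)=\sum_\omega\beta_\omega\cdot F\bigl(x_\omega;\pi_\omega(y,\bfk)\bigr).
\]
Apply the claim to the closures of the sets $\pi_\omega(\calY)$. It shows that $\nabla\Phi(w)$ lies in the conormal space of $\calY$, whose dimension is less than $\dim\prod\mathcal C_\omega$. As $\nabla\Phi(w)$ is homogeneous in $(x_\omega)$, it vanishes for some $(x_\omega)\ne0$. Thus a dense open subset of $\calY$ is covered by the singular loci of forms $\Phi$ with all $\beta_\omega\ne0$ and some $x_\omega\neq0$. These forms depend on $2^j(n_1+R)$ parameters, so
\begin{equation}\label{cover}
\codim\calY\ge\min\rk\Phi-2^j(n_1+R).
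\end{equation}

The substitution $(y,k_i)\mapsto(y+k_i,-k_i)$ flips $\omega_i$. To bound $\rk\Phi$ we may therefore assume that $x_{\mathbf 1}\ne0$, where $\mathbf 1=(1,\dots,1)$. We have
\[
\sum_{\tau\in\{0,1\}^j}(-1)^{j-\sum\tau_i}\,\Phi(y,\tau_1y,\dots,\tau_jy)=c\,\beta_{\mathbf 1}\cdot F(x_{\mathbf 1};y),
\]
where $c>0$ is the $j$th difference of $t^{d_2}$ at $t=1$. By \eqref{unif}, this gives $\rk\Phi\ge2^{-j}(n_2-n_1-2R)\ge2^{3d_2/4}$. Since $2^j(n_1+R+\kappa)\le2^{d_2/2+1}$, inequality \eqref{cover} contradicts our supposition. This proves \eqref{cubes}.

For large $P$, put $W=P^{1/2}$ and choose distinct primes $p_1,\dots,p_J\in[W,2W]$. Let $\mathcal A_j$ be the set of integer tuples $(y,k_1,\dots,k_j)$ such that all the points $y+\sum\omega_ip_ik_i$ lie in $Z_2\cap[-P,P]^{n_2}$. Then $k_i\ll W$, so $\#\mathcal A_j=\delta_jW^{(j+2)n_2}$ with $\delta_j\ll1$. Sort the elements of $\mathcal A_j$ into classes according to $(y\bmod p_{j+1},k_1,\dots,k_j)$. By \eqref{cubes}, reduced modulo $p_{j+1}$, only $O(W^{(j+1)n_2-2^j\kappa})$ classes occur. Ordered pairs in the same class correspond to elements of $\mathcal A_{j+1}$. Cauchy's inequality therefore gives $\delta_{j+1}\gg\delta_j^2W^{2^j\kappa}$. Hence $1\gg\delta_J\gg(\delta_0W^{J\kappa/2})^{2^J}$, and so $\delta_0\ll P^{-J\kappa/4}\le P^{-Ad_2}$.
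\end{proof}

\section{The leading constant}

Write $n=n_1+n_2$ and
\[
S_{a,q}=q^{-n}\sum_{x,y\bmod q}e\bigl(a\cdot F(x;y)/q\bigr),\qquad I(\gamma)=\int_{[-1,1]^n}e\bigl(\gamma\cdot F(x;y)\bigr)\,dx\,dy .
\]
Then $\sigma=\mathfrak S\mathfrak J$, where $\mathfrak S=\sum_q\sum_aS_{a,q}$ and $\mathfrak J=\int_{\R^R}I(\gamma)\,d\gamma$. The inner sum is over $a\in(\Z/q\Z)^R$ with $\gcd(a,q)=1$. We show in section 8 that both converge absolutely under the hypotheses of our theorems.

Let $X$ be a smooth hypersurface as in Theorem \ref{thmC}. Schindler \cite[sections 2 and 3]{Sch} computes Peyre's constant to be
\[
\bigl(4\zeta(\nu_1)\zeta(\nu_2)\bigr)^{-1}\sigma_\infty\prod_p\sigma_p .
\]
Here $\sigma_p$ is the $p$-adic density of zeros of $F$, and $\sigma_\infty$ is the Leray measure of the real zeros in $[-1,1]^n$ with $x\ne0$ and $y\ne0$. This computation uses only that $X$ is smooth, that $\dim X\ge3$ and that $\nu_i\ge2$. Absolute convergence gives $\mathfrak S=\prod\sigma_p$, so it remains to check that $\mathfrak J=\sigma_\infty$.

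By Fourier inversion, $\mathfrak J$ is the limit as $t\to0$ of $(2t)^{-1}$ times the volume of $\{|F|\le t\}\cap[-1,1]^n$. By smoothness and Euler's identities, $0$ is a regular value of $F$ on the product of the two unit spheres. Hence $|F|\le t$ holds on a proportion $O(tr_1^{-d_1}r_2^{-d_2})$ of the product of the spheres of radii $r_1$ and $r_2$. As $n_i>d_i$, the region $\min\{|x|,|y|\}\le r$ contributes $O(r)$, uniformly in $t$. Outside this region the zeros of $F$ are non-singular, and the limit is their Leray measure. Letting $r\to0$ gives $\mathfrak J=\sigma_\infty$. Thus the leading constant in \eqref{main} is Peyre's.

\section{The circle method ingredients}

Let $P_1,P_2\ge2$ and put $Y_i=P_i^{d_i}$. We write $f\lesssim g$ if $f\ll(P_1P_2)^\eps g$ for every $\eps>0$. For $\alpha\in(\R/\Z)^R$ define the normalised sums
\[
S_y(\alpha)=P_1^{-n_1}\sum_{|x|\le P_1}e\bigl(\alpha\cdot F(x;y)\bigr),\qquad S(\alpha)=P_2^{-n_2}\sum_{|y|\le P_2}S_y(\alpha),
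\]
and define $S_x(\alpha)$ symmetrically. Put
\[
\Delta=\Delta(\alpha)=\min_{q\ge1}\max\{q,Y_1Y_2\|q\alpha\|\},\qquad\Lambda=\min\{\Delta,Y_1,Y_2\}.
\]
Dirichlet's theorem and a direct count give
\begin{equation}\label{arcs}
\Delta\ll(Y_1Y_2)^{R/(R+1)},\qquad\meas\{\alpha:\Delta\le Q\}\ll Q^{R+1}(Y_1Y_2)^{-R}.
\end{equation}
Our Weyl inequality is the statement that, for all $\alpha$, $P_1$ and $P_2$,
\begin{equation}\label{W}
S(\alpha)\lesssim\Lambda^{-A}.
\end{equation}

\begin{theorem}\label{weylA}
The bound \eqref{W} holds with $A=B/(2^{d_1-1}E)$.
\end{theorem}

\begin{theorem}\label{weylB}
Given $R$ and $A$, there is a constant $C_0$ such that \eqref{W} holds whenever $X$ is smooth, $d_2\ge50R^2d_1$, $n_1\le n_2/16$, and $n_i\ge C_0d_12^{d_i}$ for $i=1,2$.
\end{theorem}

We also need information on the fibres. We say that $Z_2$ has \emph{type} $(\theta,G)$ if, for $Y_2\le Y_1$, $0<\lambda\le1$ and each fixed $\eps>0$,
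\begin{equation}\label{type}
\meas\Bigl\{\alpha:\max_{|y|\le P_2,\ y\notin Z_2}|S_y(\alpha)|>P_1^\eps\lambda\Bigr\}\lesssim Y_2^G\lambda^{-\theta}(Y_1Y_2)^{-R}.
\end{equation}
The definition for $Z_1$ is symmetric.

\begin{proposition}\label{fibres}
The cone $Z_2$ has type $(\grb(d_1)/\rho_1,R(R+1))$. If $R=1$ and $\rho_1\ge2^{d_1+11}$, then it has type $(1/2,26)$. The same holds for $Z_1$, with $d_2,\rho_2$ in place of $d_1,\rho_1$.
\end{proposition}

\begin{theorem}\label{count}
Suppose that \eqref{W} holds for some $A>0$. Suppose that each $Z_i$ has $O(P^{n_i-Ad_i})$ integer points of size at most $P$, and has a type $(\theta,G)$ with $G\ge2R$ and $\theta+G/A<1$. Then $\mathfrak S$ and $\mathfrak J$ converge absolutely and \eqref{main} holds.
\end{theorem}

We now deduce the results of the introduction. In each case \eqref{codimZ} or \eqref{codimZs} gives $\codim Z_i>R$, so $U$ is dense.

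\begin{proof}[Proof of Theorem \ref{thmB}]
Take $A$ from Theorem \ref{weylA}, and put $\rho_1=B-Ad_2$ and $\rho_2=B-Ad_1$. By \eqref{codimZ} we have $\codim Z_i>Ad_i$. Since $d_1\le2^{d_1-1}$ and $E\ge d_2$, we have $\rho_2\ge B(1-1/d_2)$. Hence
\[
\grb(d_2)/\rho_2\le R(R+1)d_22^{d_2-1}/B .
\]
The same upper bound holds for $\grb(d_1)/\rho_1$. This is clear if $d_1=d_2$, and otherwise it follows from $\rho_1\ge B/2$ and $2\grb(d_1)\le\grb(d_2)$. By \eqref{new} and Proposition \ref{fibres}, Theorem \ref{count} applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmC}]
We may assume that $\eta\le1$, and we take $\eta=1$ for Theorem \ref{thmC}. Fix an integer $A>52$ with $(1+\eta/2)^{-1}+R(R+1)/A<1$. Let $C_0\ge2$ be as in Theorem \ref{weylB}, and let $C$ be large in terms of $R$, $\eta$, $A$ and $C_0$. In all cases $\min\{n_1,n_2\}\ge Cd_12^{d_1}$.

Suppose first that $\min\{n_1,n_2\}\ge2RAd_22^{d_1}$, as happens in Theorem \ref{thmC}(ii). Lemma \ref{smooth} gives $B\ge\min\{n_1,n_2\}-2R$, and $E\le3Rd_2$. So \eqref{W} follows from Theorem \ref{weylA}. We take $\rho_1=n_1-2R-Ad_2$ and $\rho_2=n_2-2R-Ad_1$. Then $\codim Z_i\ge Ad_i$ by \eqref{codimZs}.

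In the opposite case we have $d_2>Cd_1/(2RA)$. For large $C$ the hypotheses then give $n_2\ge C_0d_12^{d_2}$ and $n_1<2RAd_22^{d_1}\le2^{d_2/4}$. So \eqref{W} follows from Theorem \ref{weylB}. We take $\rho_1=n_1/2$ and $\rho_2=n_2-n_1-2R$. Then $Z_1=\{0\}$ by Lemma \ref{smooth}, and Lemma \ref{sparse} bounds the number of points on $Z_2$.

In both cases $\rho_1\ge n_1/2\ge2\grb(d_1)$, and $\rho_2/n_2$ is as close to $1$ as we please once $C$ is large. Thus $\rho_2\ge(1+\eta/2)\grb(d_2)$ in Theorem \ref{thmA}, and $\rho_2\ge2^{d_2+11}$ in Theorem \ref{thmC}. Proposition \ref{fibres} and Theorem \ref{count} now give \eqref{main}. The constant was identified in section 3.
\end{proof}

\section{Exponential sums}

In this section $P$ is one of $P_1$ and $P_2$, and the ordering of the degrees plays no role.

\subsection{Differencing}
For a real function $\psi$ on $\Z^n$, let $\calS(\psi)$ be the maximum of $P^{-n}|\sum_{z\in\mathcal R}e(\psi(z))|$ over all boxes $\mathcal R\subset[-P,P]^n$ with sides parallel to the axes. Let $\psi$ be a polynomial of degree at most $d$, whose part of degree $d\ge 2$ is $f$. Weyl differencing and Davenport's shrinking lemma \cite[Lemmas 2.1--2.4]{Bir} give, for $1\le T\le P$,
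\begin{equation}\label{weyl}
\calS(\psi)^{2^{d-1}}\lesssim T^{-(d-1)n}\,\#\bigl\{\bfh\in(\Z^n)^{d-1}:|\bfh|\le T,\ \|\nabla\partial_\bfh f\|\le T^{d-1}P^{-d}\bigr\},
\end{equation}
uniformly in the coefficients.

Write $D_h\psi(z)=\psi(z+h)-\psi(z)$. If $\mathcal H$ is a set of integer vectors of size $O(P)$, then averaging over shifts and Cauchy's inequality give van der Corput's inequality
\begin{equation}\label{vdc}
\calS(\psi)^2\ll(\#\mathcal H)^{-2}\sum_{h,h'\in\mathcal H}\calS(D_{h-h'}\psi).
\end{equation}

Let $j\ge1$ and $w_i=2^{(i-j-1)/2}$ for $1\le i\le j$, so that $\sum w_i<3$. Let $0<\rho\le n$, and let $\Omega$ be as in Lemma \ref{slice} with $\codim\Omega\ge\rho/2$. That lemma provides lattices $L_i$ of rank $\lceil\rho w_i/8\rceil$. Given $1\le T\le P$, call $\bfh$ \emph{admissible} if $0\ne h_i\in L_i$ and $|h_i|\le2T^{w_i}$ for all $i$. An admissible tuple lies outside $\Omega$ and has $\prod|h_i|\ll T^3$.

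Let $m_i\le P/T^{w_i}$ be positive integers, with product $m$. Apply \eqref{vdc} successively to the sets $\mathcal H_i=\{m_ih:h\in L_i,\ |h|\le T^{w_i}\}$. The diagonal terms of the $i$th step contribute $O((\#\mathcal H_i)^{-2^{-i}})$ to $\calS(\psi)$, and $\#\mathcal H_i\gg T^{\rho w_i^2/8}$. Hence
\begin{equation}\label{nested}
\calS(\psi)\ll T^{-\rho/2^{j+4}}+\max_{\bfh\text{ admissible}}\calS(D_{m_1h_1}\cdots D_{m_jh_j}\psi)^{2^{-j}}.
\end{equation}
If $\psi$ is a form of degree $d=j+1$, the last phase is linear. Summing geometric series gives the following.

\begin{lemma}\label{linear}
In this situation, with $j=d-1$, either $\calS(\psi)\ll T^{-\rho/2^{d+3}}$, or there is an admissible $\bfh$ such that all but at most $\rho/16$ coordinates of $m\nabla\partial_\bfh\psi$ lie within $T/P$ of an integer.
\end{lemma}

The next lemma allows us to stop differencing early. It is a version of \cite[Proposition 2.1]{DW} that is uniform in the coefficients, and the induction is theirs. Working modulo $p^2$ makes the last step elementary.

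\begin{lemma}\label{early}
Let $f=(f_1,\dots,f_R)$ be integral forms of degree $d$ with coefficients $O(Y)$. Let $1\le j\le d-2$, let $p>d$ be a prime with $p^3\ll P$, and put $T_i=p^{2^{i-j}}$. Let $m_i\ll P/T_i$, for $1\le i\le j$, be positive integers with product $m$. Suppose that $\gamma\in\R^R$ and $b\in\Z^R$ satisfy
\[
\|m\gamma-b/p^2\|\ll(Yp^2P^{d-j})^{-1}.
\]
Then $\calS(\gamma\cdot f)\ll p^{-\rk_p(b\cdot f)/2^j}$.
\end{lemma}

\begin{proof}
For integer vectors with $|h_l|\le T_l$, let $\psi_i=D_{m_1h_1}\cdots D_{m_ih_i}(\gamma\cdot f)$ and let $r_i=\rk_p\partial_{(h_1,\dots,h_i)}(b\cdot f)$. We show by descending induction that $\calS(\psi_i)\ll T_i^{-r_i}$. The case $i=0$ is the lemma.

We have $\psi_j=m\gamma\cdot\tilde f$, where $\tilde f$ is a system of integral polynomials of degree at most $d-j$. Its part of degree $d-j$ is $\partial_\bfh f$. Since $\prod T_i\le p^2$, its coefficients in degree $l$ are $O(Yp^2P^{d-j-l})$. Partial summation therefore gives $\calS(\psi_j)\ll\calS(g/p^2)$, where $g=b\cdot\tilde f$. Now $g(u+pv)\equiv g(u)+pv\cdot\nabla g(u)$ modulo $p^2$. The sum over $v_l$ is $O(P/p)$, and it is $O(p)$ unless $p\mid\partial_lg(u)$. As $p^3\ll P$, we obtain
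\[
\calS(g/p^2)\ll\sum_{I\subset\{1,\dots,n\}}p^{-(n-\#I)}\,p^{-n}\,\#\{u\bmod p:\ p\mid\partial_lg(u)\text{ for }l\in I\}.
\]
The parts of degree $d-j-1$ of these equations define a cone of codimension at least $r_j-(n-\#I)$. The equations themselves define a set of at least the same codimension. So $\calS(\psi_j)\ll p^{-r_j}$.

By \eqref{drop}, there are $O(T_i^{n-r_{i-1}+r})$ vectors $h_i$ with $r_i=r$. Hence \eqref{vdc} and the induction hypothesis give
\[
\calS(\psi_{i-1})^2\ll T_i^{-n}\sum_{|h_i|\le T_i}T_i^{-r_i}\ll T_i^{-r_{i-1}}=T_{i-1}^{-2r_{i-1}}.\qedhere
\]
\end{proof}

\subsection{Choosing the multipliers}

\begin{lemma}\label{lattice}
Fix $j\ge1$ and $\delta>0$. Let $M_1,\dots,M_j\ge1$, let $V$ be sufficiently large, and let $Q\ge V^{R+\delta}$. Suppose that
\[
\Delta(\alpha)>\max\Bigl\{V^R,\ \frac{Y_1Y_2V^{R-1+\delta}}{QM_1\cdots M_j}\Bigr\}.
\]
Then there are positive integers $m_i\le M_i$, with product $m$, such that the system
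\begin{equation}\label{approx}
|q|\le Q,\qquad|qm\alpha-b|\le1/V
\end{equation}
has two solutions $(q,b)$ and $(q',b')$ that form part of a basis of $\Z^{R+1}$. The vector $c=q'b-qb'$ is non-zero. If the $M_i$ are all equal, then the $m_i$ may be taken to be equal.
\end{lemma}

\begin{proof}
Consider the norms $N_m(q,b)=\max\{|q|/Q,V|qm\alpha-b|\}$. Suppose that no permitted $m$ admits two independent integer vectors of norm at most $1$. Put $\tau=V^R/Q\le V^{-\delta}$. By Minkowski's second theorem, each such $m$ admits a primitive vector $(q_m,b_m)$ of norm at most $\tau$. We may take $1\le q_m\le V^R$.

Let $\ell$ be the least prime not dividing $q_1$. Then $\ell\ll\log V$, so $\ell^j\le V^\delta$. For $t=0,1,2,\dots$, let $m_i$ be the largest power of $\ell$ not exceeding $\min\{M_i,\ell^t\}$. This gives a sequence of values of $m$ that starts at $1$, grows by a factor at most $\ell^j$ at each step, and ends above $\ell^{-j}\prod M_i$. We claim that $(q_m,b_m)=(q_1,mb_1)$ along this sequence. If this holds for $m$, and $m'$ is the next term, then $(q_1,m'b_1)$ is primitive and has $N_{m'}$-norm at most $\ell^j\tau\le1$. By our supposition it equals $(q_{m'},b_{m'})$, which proves the claim. The last term gives
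\[
|q_1\alpha-b_1|\le\frac{\tau}{Vm}\le\frac{V^{R-1+\delta}}{QM_1\cdots M_j},
\]
contrary to the hypothesis on $\Delta$.

So some $m$ admits two independent vectors $v_1,v_2$ of norm at most $1$, and we may take $v_1$ primitive. The integer points in their span have a basis $v_1,v_2'$, where either $v_2'=v_2$ or $v_2'=s_1v_1+s_2v_2$ with $|s_i|\le1/2$. Both basis vectors satisfy \eqref{approx}. Finally, $c=0$ would force $q=q'=0$ by independence, and then $b=0$ by \eqref{approx}.
\end{proof}

\subsection{Proof of Proposition \ref{fibres}}
By symmetry it suffices to treat $Z_2$. Write $d=d_1$, $\rho=\rho_1$, $P=P_1$ and $Y=Y_2\le P^d$. Let $y\notin Z_2$ and $|y|\le P_2$. We first record Birch's bound in the form
\begin{equation}\label{birch}
S_y(\alpha)\lesssim(\Delta/Y^R)^{-(R+1)\rho/\grb(d)}.
\end{equation}
Apply \eqref{weyl} to $\alpha\cdot F(\cdot;y)$ and put $V=T^{d-1}Y$. The entries of the $R\times n_1$ matrix $\nabla_x\partial_\bfh F$ are $O(V)$. If this matrix has rank $R$ for some $\bfh$ counted in \eqref{weyl}, then Cramer's rule gives $1\le q\ll V^R$ with $\|q\alpha\|\ll V^R/(Y_1Y_2)$. Choose $T$ so that $V^R$ is a small constant multiple of $\Delta$, which rules this out. We have $T\le P$ by \eqref{arcs}, and \eqref{birch} is trivial if $T<1$. The $\bfh$ for which the rank is less than $R$ form a cone that meets the diagonal in $V_{1,y}^*$, so its codimension is at least $\rho$. Thus $S_y(\alpha)\lesssim T^{-\rho/2^{d-1}}$, which is \eqref{birch}. The first assertion of the proposition follows from \eqref{birch} and \eqref{arcs}.

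For the second assertion we use the second moment argument of \cite[section 3]{DW}, in the following form.

\begin{lemma}\label{moment}
Let $\calM$ be a non-empty set of positive integers of size $P^{O(1)}$. Let $\calE\subset\R/\Z$ be a union of $P^{O(1)}$ intervals, of measure $\mu$, where $\min\{\mu,1-\mu\}\ge P^{-O(1)}$. Then
\[
\meas\{\alpha:m\alpha\in\calE\text{ for all }m\in\calM\}\lesssim\frac{\mu}{(1-\mu)\#\calM}.
\]
\end{lemma}

\begin{proof}
Let $g=\mathbf 1_\calE-\mu$, so that $\int g^2=\mu(1-\mu)$. Truncating its Fourier series at a large power of $P$ makes a negligible error in $L^2$. Parseval's identity, Cauchy's inequality and the divisor bound then give
\[
\int\Bigl|\sum_{m\in\calM}g(m\alpha)\Bigr|^2d\alpha\lesssim\mu(1-\mu)\#\calM .
\]
On the set in question the sum equals $(1-\mu)\#\calM$.
\end{proof}

Let $R=1$ and $\rho\ge2^{d+11}$. For $d\le2^{10}$ the first assertion suffices, so let $d>2^{10}$. We must show that the measure in \eqref{type} is $\lesssim Y^{25}\lambda^{-1/2}P^{-d}$. We may assume that $P$ is large and that $\lambda>P^{-2d}$. The forms $f=F(\cdot;y)$ have rank at least $\rho$ and coefficients $O(Y)$.

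Let $s\ge2$ be the least integer with $P^{-12s}\le\lambda$, and put $j=d-s\ge1$. The condition $\rk f<\rho$ is given by fixed integral polynomials in the coefficients of $f$. So the primes with $\rk_pf<\rho$ divide a non-zero integer of size $P^{O(1)}$. Hence there is a set of $O(1)$ primes $p\asymp P^{1/3}$, independent of $y$, such that every $f$ has $\rk_pf\ge\rho$ for one of them.

For each of these primes let $\calE=\{\gamma:\|\gamma-p^{-2}\|>(Yp^2P^s)^{-1}\}$. Let $\calM$ be the set of products $m_1\cdots m_j$ with $m_i\le P/T_i$, as in Lemma \ref{early}. The divisor bound gives $P^jp^{-2}\lesssim\#\calM$. If $\rk_pf\ge\rho$ and $m\alpha\notin\calE$ for some $m\in\calM$, then Lemma \ref{early} gives $S_y(\alpha)\ll p^{-2^{s+11}}\ll\lambda$. By Lemma \ref{moment}, the measure in \eqref{type} is therefore
\[
\lesssim YP^{2s+4/3-d}\le YP^{3s-d}\le YP^6\lambda^{-1/4}P^{-d}.
\]
This suffices if $\lambda\le P^{-24}$ or $Y\ge P^{1/4}$.

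Otherwise put $T=\lambda^{-1/144}\le P^{1/6}$. Let $\Omega$ be the set of $(d-1)$-tuples $\bfh$ for which all but at most $\rho/16$ coordinates of $\nabla\partial_\bfh f$ vanish. By \eqref{diag} its codimension is at least $15\rho/16$. Lemma \ref{linear} shows that $S_y(\alpha)\ll T^{-256}\le\lambda$, unless $m\alpha$ lies in
\[
\calE=\{\gamma:\|q\gamma\|\le T/P\text{ for some }1\le q\ll YT^3\}
\]
for every product $m$ allowed there. Neither $\calE$ nor the set $\calM$ of these products depends on $y$. We have $\meas\calE\ll YT^4/P\le P^{-1/12}$ and $P^{d-1}T^{-3}\lesssim\#\calM$. So Lemma \ref{moment} gives the bound $\lesssim YT^7P^{-d}$, which suffices.\qed

\section{Differencing in one set of variables}

The following lemma replaces differencing in $y$. It is essential that the coefficients of the $\chi_i$ are unrestricted.

\begin{lemma}\label{det}
Fix positive integers $r,d,N$ and $\delta>0$. Let $T\ge2$ and $\calU\subset\Z^r\cap[-T,T]^r$. Let $z_1,\dots,z_N\colon\calU\to\Z$ satisfy $|z_i(u)-\chi_i(u)|\le T^{-\delta}$ on $\calU$, where the $\chi_i$ are real polynomials of degree less than $d$. Suppose that the span of the $z_i$ contains the restrictions to $\calU$ of some real forms of degree $d$ with no common zero in $\C^r\setminus\{0\}$. Then $\#\calU$ is bounded in terms of $r,d,N$ and $\delta$.
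\end{lemma}

\begin{proof}
Give each $u_i$ weight $1$ and each $z_i$ weight $d$. Let $E_w\subset\R^{\calU}$ be spanned by the monomials $u^az^b$ of weight at most $w$, with $E_{-1}=0$. Polynomials separate points, so $E_w=\R^\calU$ for large $w$.

By Macaulay's theorem, every monomial in $u$ of degree at least $rd$ lies in the ideal of the given forms. On $\calU$ these forms are linear combinations of the $z_i$. So $E_w$ is spanned by $E_{w-1}$ and the monomials $u^az^b$ of weight $w$ whose degree in $u$ is less than $rd$. Such a monomial has degree greater than $w/d-r$ in $z$, and it is congruent to $u^a(z-\chi)^b$ modulo $E_{w-1}$. Its Euclidean distance from $E_{w-1}$ is therefore at most
\[
(\#\calU)^{1/2}\,T^{rd-\delta(w/d-r)}\le T^{\delta(w_0-w)/d},
\]
where $w_0$ depends only on $r$, $d$ and $\delta$.

Choose from these monomials a basis of $\R^\calU$ adapted to the filtration. Its determinant is a non-zero integer, whose absolute value is at most the product of the above distances. So the mean weight of the basis elements is at most $w_0$, and at least half of them have weight at most $2w_0$. The number of such monomials is bounded.
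\end{proof}

\begin{proof}[Proof of Theorem \ref{weylA}]
Fix a small $\eta>0$ and put $T=\Lambda^{1/E-\eta}\le\min\{P_1,P_2\}$. We may assume that $T$ is large. Put
\[
V=T^{d_1+d_2-1+\delta},\qquad Q=Y_1T^{1-d_1-\delta},\qquad M_1=\dots=M_{d_2}=P_2/T .
\]
Then $Q\prod M_i=Y_1Y_2/V$. For small $\delta$ we have $V^{R+\delta}T^{d_1-1+\delta}<\Lambda$. So Lemma \ref{lattice} applies. It provides $m=m_1^{d_2}$, the vectors $(q,b)$ and $(q',b')$, and $c\ne0$.

For a $(d_1-1)$-tuple $\bfh$ put $v_l(y)=\partial_\bfh\,\partial F/\partial x_l$. This is an $R$-tuple of forms of degree $d_2$ in $y$. By \eqref{weyl} and H\"older's inequality,
\begin{equation}\label{start}
|S(\alpha)|^{2^{d_1-1}}\lesssim T^{-(d_1-1)n_1}P_2^{-n_2}\sum_{|\bfh|\le T}\#\calY(\bfh),
\end{equation}
where $\calY(\bfh)$ is the set of integer vectors $|y|\le P_2$ with $\|\alpha\cdot v_l(y)\|\le T^{d_1-1}/Y_1$ for all $l$.

Let $r=r(\bfh)$ be the codimension of the cone $\{y:c\cdot v_l(y)=0\text{ for all }l\}$. We claim that
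\begin{equation}\label{saving}
\#\calY(\bfh)\ll P_2^{n_2}T^{-r}.
\end{equation}
We may assume that $r\ge1$. By Lemma \ref{slice} there is a linear map $L\colon\Z^r\to\Z^{n_2}$, with entries $O(1)$, such that the forms $c\cdot v_l(Lu)$ have no common zero in $\C^r\setminus\{0\}$. Fix $y_0\in\Z^{n_2}$, and let $\calU$ be the set of $|u|\le T$ with $y_0+m_1Lu\in\calY(\bfh)$. We have
\[
\alpha\cdot v_l(y_0+m_1Lu)=m\alpha\cdot v_l(Lu)+\psi_l(u),\qquad\deg\psi_l<d_2 .
\]
For $u\in\calU$ let $a_l(u)$ be the integer nearest to this number, and put
\[
z_l=qa_l(u)-b\cdot v_l(Lu),\qquad z_l'=q'a_l(u)-b'\cdot v_l(Lu).
\]
Since $v_l(Lu)\ll T^{d_1+d_2-1}$, it follows from \eqref{approx} that $z_l-q\psi_l$ and $z_l'-q'\psi_l$ are $O(T^{-\delta})$. Moreover $qz_l'-q'z_l=c\cdot v_l(Lu)$. Lemma \ref{det}, with $\delta/2$ in place of $\delta$, gives $\#\calU\ll1$. As $m_1T\le P_2$, only $O(P_2^{n_2})$ vectors $y_0$ give a non-empty $\calU$. Summing over them proves \eqref{saving}.

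The cone of pairs $(\bfh,y)$ with $c\cdot v_l(y)=0$ for all $l$ meets the subspace $h_1=\dots=h_{d_1-1}$ in a subset of $V_1^*$. So it has codimension at least $B$. Hence $O(T^{(d_1-1)n_1-B+r})$ of the tuples in \eqref{start} have $r(\bfh)=r$. It follows that $|S(\alpha)|^{2^{d_1-1}}\lesssim T^{-B}$. As $\eta$ is arbitrary, the theorem follows.
\end{proof}

\section{Degrees of different size}

In this section we prove Theorem \ref{weylB}. We assume its hypotheses, with $C_0$ large, and we may assume that $\Lambda$ is large. By \eqref{unif},
\begin{equation}\label{big}
\rk\bigl(\beta\cdot F(x;\cdot)\bigr)\ge7n_2/8\qquad(\beta\ne0,\ x\ne0),
\end{equation}
over $\C$ and over $\Fbar_p$ for large $p$. The vector $x=0$ contributes $O(P_1^{-n_1})=O(\Lambda^{-A})$ to $S(\alpha)$. Put $N=24R^2d_1$, so that $d_2\ge2N+2$. The next three lemmas cover all cases.

In the first, the linear variable left by Weyl differencing in $x$ supplies a multiplier that moves $\alpha$ close to a fraction of our choice.

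\begin{lemma}
If $\Lambda\ge P_2^{3Rd_1}$, then $S(\alpha)\lesssim\Lambda^{-A}$.
\end{lemma}

\begin{proof}
Let $t\ge1$ be the largest integer with $P_2^{3Rtd_1}\le\Lambda$, and put
\[
s=td_1,\qquad j=d_2-s,\qquad W=\lfloor P_2^{1/3}\rfloor,\qquad T=W^t .
\]
Then $s\le d_2/3$, so $t\le j\le d_2-2$. Also $T\le P_1$ and $\Lambda\ll W^{18Rs}$. Choose distinct primes $p_1,\dots,p_t\in[W,2W]$, and let $r\asymp T$ be their product.

We apply Lemma \ref{lattice} with $V=P_2^{2s}$, $Q=Y_1/(4T^{d_1})$ and a small $\delta$. We take $M_i=P_2W^{-2-2^{i-j}}$ for $i\le t$, and $M_i=P_2W^{-2^{i-j}}$ for $t<i\le j$. Note that
\begin{equation}\label{size}
T^{d_1+2}W^2P_2^s\le V .
\end{equation}
Hence $Q\prod M_i\ge Y_1Y_2/(4V)$, and the hypotheses of the lemma follow from $\Lambda\ge P_2^{3Rs}$. We obtain $m=\prod m_i$ and the vectors $(q,b)$ and $(q',b')$.

By the Chinese remainder theorem there are integers $0\le u,u'<r^2$ with $\gcd(u,u',r)=1$ and $uq+u'q'=r^2z$ for some $z\in\Z$. Put $b''=ub+u'b'$. Our two vectors are part of a basis, so no $p_i$ divides $b''$. By \eqref{approx},
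\begin{equation}\label{target}
|z|\le2Q,\qquad|zm\alpha-b''/r^2|\le2/V .
\end{equation}

Inequality \eqref{start} holds for any $1\le T\le P_1$. For $y\in\calY(\bfh)$ we have $\|z\alpha\cdot v_l(y)\|\le1/(2T)$ for all $l$. We majorise each of these $n_1$ conditions by a constant multiple of the Fej\'er kernel $T^{-2}|\sum_{h=1}^Te(h\,\cdot)|^2$ and expand. This adds a vector $h_{d_1}$ to the tuple $\bfh$ and gives
\begin{equation}\label{fejer}
|S(\alpha)|^{2^{d_1-1}}\lesssim T^{-d_1n_1}\sum_{|h_1|,\dots,|h_{d_1}|\le T}\calS(z\alpha\cdot\partial_\bfh F).
\end{equation}
Here $\partial_\bfh F$ is a system of forms in $y$ with coefficients $O(T^{d_1})$, and $\calS$ is formed with $P=P_2$.

For $p=p_i$, consider the cone of tuples $\bfh$ over $\Fbar_p$ with $\rk(b''\cdot\partial_\bfh F)<n_2/2$. By \eqref{big} it meets the diagonal only at $0$, so it has codimension at least $n_1$. The tuples that lie in this cone modulo every $p_i$ therefore contribute $O(r^{-n_1})=O(T^{-n_1})$ to \eqref{fejer}.

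For any other tuple, choose $p=p_i$ with $\rk_p(b''\cdot\partial_\bfh F)\ge n_2/2$. Multiply $m_1,\dots,m_{t-1}$ by the squares of the other $t-1$ primes. The new multipliers have the size allowed in Lemma \ref{early}, and their product is $m'=mr^2/p^2$. By \eqref{target} and \eqref{size},
\[
m'z\alpha-b''/p^2\ll T^2/V\ll(T^{d_1}p^2P_2^s)^{-1}.
\]
Lemma \ref{early} gives $\calS(z\alpha\cdot\partial_\bfh F)\ll W^{-n_2/2^{j+1}}$.

Finally, $tn_1\ge C_0s2^{d_1}$, and $n_2/2^{j+1}\ge C_0d_12^{s-1}\ge C_0s2^{d_1-1}$ because $s\ge d_1$. Hence $S(\alpha)\lesssim W^{-C_0s}\ll\Lambda^{-C_0/(18R)}$.
\end{proof}

\begin{lemma}
If $Y_1<P_2^{3Rd_1}$ and $\Delta>P_2^N$, then $S(\alpha)\lesssim\Lambda^{-A}$.
\end{lemma}

\begin{proof}
Put $s=N/2$, $j=d_2-s$ and
\[
T=P_2^{1/(8R)},\qquad V=P_2^{s/(2R)},\qquad Q=P_2^{3s/4},\qquad M_i=P_2/T^{w_i}\quad(1\le i\le j).
\]
Then $Y_1T^{s+2}=o(V)$ and $QT^{s-1}P_2^{-s}=o(1)$ as $P_2\to\infty$. The maximum in Lemma \ref{lattice} is at most $P_2^{2s}<\Delta$. So that lemma provides $m$, $(q,b)$, $(q',b')$ and $c\ne0$.

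Let $0<|x|\le P_1$ and $f=c\cdot F(x;\cdot)$. We use \eqref{nested} with $\rho=n_2/2$ and $\Omega=\{\bfk:\rk\partial_\bfk f<\rho/2\}$, as \eqref{drop} and \eqref{big} permit. For admissible $\bfk$ the differenced phase has degree at most $s$, and its part of degree $s$ is $m\alpha\cdot\partial_\bfk F$. Apply \eqref{weyl} to it. We have to count the $(s-1)$-tuples $|\bfk'|\le T$ for which there are integers $a_l$ with
\[
|m\alpha\cdot v_l-a_l|\le T^{s-1}P_2^{-s},\qquad\text{where }v_l=\partial_{\bfk'}\partial_\bfk\,\partial F/\partial y_l\ll Y_1T^{s+2}.
\]
By \eqref{approx}, the integers $qa_l-b\cdot v_l$ and $q'a_l-b'\cdot v_l$ are $o(1)$, so they vanish. Hence $c\cdot v_l=0$ for all $l$. By \eqref{diag}, this happens for a proportion $O(T^{-\rho/2})$ of the tuples $\bfk'$. Therefore
\[
S_x(\alpha)\lesssim T^{-\rho/2^{d_2}}\le P_2^{-C_0d_1/(16R)}\le Y_1^{-A}.\qedhere
\]
\end{proof}

\begin{lemma}
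If $\Delta\le P_2^N$, then $S(\alpha)\lesssim\Lambda^{-A}$.
\end{lemma}

\begin{proof}
Write $\alpha=a/q+\vartheta$ with $\gcd(a,q)=1$ and $\Delta=q\max\{1,|\vartheta|Y_1Y_2\}$. Write $x=gx'$ with $g\ge1$ and $x'$ primitive. The non-zero $x$ with $g^{d_1}>\Delta^{1/8}$ or $|x|^{d_1}<Y_1\Delta^{-1/8}$ contribute $O(\Delta^{-(n_1-1)/(8d_1)})$ to $S(\alpha)$, which is acceptable.

Fix any other non-zero $x$. Write $g^{d_1}a/q=a'/q'$ in lowest terms, and put $\vartheta'=g^{d_1}\vartheta$ and $\xi=|\vartheta'||x'|^{d_1}Y_2$. Then the phase of $S_x(\alpha)$ is $(a'/q'+\vartheta')\cdot F(x';y)$, and
\begin{equation}\label{qxi}
\Delta^{3/4}\le q'\max\{1,\xi\}\le\Delta .
\end{equation}
Put $T=\Delta^{1/(16N)}\le P_2^{1/16}$. We show that $S_x(\alpha)\lesssim T^{-n_2/2^{d_2+3}}$, which is at most $\Delta^{-A}$ for large $C_0$. For a $(d_2-1)$-tuple $\bfk$ write $v_l=\partial_\bfk\,\partial F(x';y)/\partial y_l\in\Z^R$.

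Suppose first that $q'$ has a prime factor $p>T$. Any $\bfk$ counted in \eqref{weyl} satisfies
\[
q'\|a'\cdot v_l/q'\|\ll q'(1+\xi)T^{d_2-1}/Y_2=o(1).
\]
So $p\mid a'\cdot v_l$ for all $l$. Neither $a'$ nor $x'$ vanishes modulo $p$. By \eqref{big} and \eqref{diag}, the proportion of such $\bfk$ is $O(T^{-n_2/2})$, which suffices.

Suppose from now on that all prime factors of $q'$ are at most $T$. Every divisor of $q'$ is then a product of $d_2-1$ integers not exceeding $P_2/T$. Indeed, grouping its prime factors greedily gives at most $2N+1$ such integers, since all but one exceed $P_2^{1/2}$.

Let $\Omega$ be the set of complex tuples $\bfk$ with the following property: for some $\beta\ne0$ and $\tilde x\ne0$, all but at most $n_2/16$ coordinates of $\nabla_y\partial_\bfk(\beta\cdot F(\tilde x;y))$ vanish. By \eqref{big} and \eqref{diag},
\[
\codim\Omega\ge7n_2/8-n_2/16-n_1-R\ge n_2/2 .
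\]
We use Lemma \ref{linear} with this $\Omega$ and $\rho=n_2$. The lattices $L_i$ depend only on $F$. It suffices to find multipliers for which the inequalities
\begin{equation}\label{bad}
\|m(a'/q'+\vartheta')\cdot v_l\|\le T/P_2\qquad(l\in I)
\end{equation}
cannot hold with $\bfk$ admissible and $\#I\ge15n_2/16$.

For such $I$, regard the $\beta\cdot v_l$ with $l\in I$ as multihomogeneous forms in $\beta$, $x'$ and the $k_i\in\C L_i$. They have no common zero in the corresponding product of projective spaces. By compactness,
\begin{equation}\label{real}
\max_{l\in I}|\vartheta'\cdot v_l|\asymp\xi Y_2^{-1}\prod|k_i| .
\end{equation}
By the Nullstellensatz, the greatest common divisor of their values is bounded when $\beta$ and $x'$ are primitive and each $k_i$ is primitive in $L_i$. Since $\gcd(a',q')=1$, it follows that
\begin{equation}\label{gcd}
\gcd\bigl(q',\ a'\cdot v_l\ (l\in I)\bigr)\ll\prod|k_i|\ll T^3 .
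\end{equation}

If $q'\ge\Delta^{1/4}$, choose $q_0\mid q'$ with $T^4\le q_0<T^5$, and take $m=q'/q_0$. Then $m\vartheta'\cdot v_l\ll\Delta T^3/Y_2\le1/P_2$. So \eqref{bad} gives $\|a'\cdot v_l/q_0\|\ll T/P_2=o(1/q_0)$. Thus $q_0\mid a'\cdot v_l$ for all $l\in I$, contrary to \eqref{gcd}.

If $q'<\Delta^{1/4}$, then $\xi\ge\Delta^{1/2}\ge T^6$ by \eqref{qxi}. Start from multipliers with product $q'$, and double them one at a time for as long as $m_i\le P_2/T^{w_i}$. The product rises from $q'$ to $\gg P_2^{d_2-1}T^{-3}$. The number $T^2P_2^{d_2-1}/\xi$ lies in this range, so we can choose $m\asymp T^2P_2^{d_2-1}/\xi$ with $q'\mid m$. Now \eqref{real} gives
\[
T^2/P_2\ll\max_{l\in I}|m\vartheta'\cdot v_l|\ll T^5/P_2=o(1),
\]
which again contradicts \eqref{bad}.
\end{proof}

\section{Major and minor arcs}

We now assume the hypotheses of Theorem \ref{count}, which are symmetric in the two factors. They imply $A>2R\ge R+1$. Since $0\in Z_i$, they also imply $n_i\ge Ad_i$, so $\nu_i\ge2$. In this section $\delta>0$ is a small constant and $K$ is a large one, and both may change from line to line.

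Let $M(\alpha)$ be the maximum in \eqref{type}. Integrating \eqref{type} gives, for $Y_2\le Y_1$ and $0<\lambda\le1$,
\begin{equation}\label{tail}
\int\min\{M(\alpha),\lambda\}\,d\alpha\lesssim Y_2^G\lambda^{1-\theta}(Y_1Y_2)^{-R}.
\end{equation}
If $2Q^2<Y_1Y_2$, the set $\{\Delta\le Q\}$ is the disjoint union of the arcs
\begin{equation}\label{major}
\alpha=a/q+\gamma/(Y_1Y_2),\qquad\gcd(a,q)=1,\qquad q\max\{1,|\gamma|\}\le Q .
\end{equation}

\begin{lemma}\label{onefibre}
For each $y\in\Z^{n_2}\setminus Z_2$ there is a number $c(y)\ge0$ such that, whenever $Y_1\ge(2|y|)^{d_2}$,
\[
\#\{|x|\le P_1:x\notin Z_1,\ F(x;y)=0\}=c(y)P_1^{\nu_1}+O(|y|^KP_1^{\nu_1-\delta}).
\]
The symmetric statement holds for $x\notin Z_1$.
\end{lemma}

\begin{proof}
We may drop the condition $x\notin Z_1$, since $A>R$. Take $P_2=2|y|$ and $1\le Q\le P_1^{1/(2R+4)}$. On the arcs \eqref{major}, splitting into residue classes gives
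\[
S_y(\alpha)=q^{-n_1}\sum_{x\bmod q}e\bigl(a\cdot F(x;y)/q\bigr)\int_{[-1,1]^{n_1}}e\bigl(\gamma\cdot F(x;y)/Y_2\bigr)\,dx+O(Q/P_1).
\]
On their complement we use \eqref{birch} and \eqref{tail}. We obtain
\[
Y_1^R\int S_y(\alpha)\,d\alpha=\Psi_y(Q)+O\bigl(P_1^{-1/2}+P_1^\eps|y|^KQ^{-\delta}\bigr),
\]
where $\Psi_y(Q)$ does not depend on $P_1$. For $Q\le Q'\le2Q$, apply this to $Q$ and $Q'$ with $P_1=(2Q)^{2R+4}Y_2$. It gives $\Psi_y(Q')-\Psi_y(Q)\ll|y|^KQ^{-\delta}$. So $\Psi_y(Q)=c(y)+O(|y|^KQ^{-\delta})$ for some $c(y)$. Taking $Q=P_1^{1/(2R+4)}$ proves the formula, and $c(y)\ge0$ follows on letting $P_1\to\infty$.
\end{proof}

Let $N_U(P_1,P_2)$ count the integer zeros of $F$ with $|x|\le P_1$, $|y|\le P_2$, $x\notin Z_1$ and $y\notin Z_2$.

\begin{lemma}\label{boxes}
The series $\mathfrak S$ and the integral $\mathfrak J$ converge absolutely. For all $P_1,P_2\ge2$,
\[
N_U(P_1,P_2)=P_1^{\nu_1}P_2^{\nu_2}\bigl(\sigma+O(\min\{P_1,P_2\}^{-\delta})\bigr).
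\]
\end{lemma}

\begin{proof}
On the arcs \eqref{major} we have the usual approximation
\begin{equation}\label{app}
S(\alpha)=S_{a,q}I(\gamma)+O(Q/\min\{P_1,P_2\}).
\end{equation}
Given $a$, $q$ and $\gamma$, take $Q=q\max\{1,|\gamma|\}$ and $P_1=P_2=(2Q)^{A+1}$. Then $\Lambda=\Delta=Q$, and \eqref{W} gives
\begin{equation}\label{local}
S_{a,q}I(\gamma)\ll\bigl(q\max\{1,|\gamma|\}\bigr)^{-A+\eps}.
\end{equation}
As $A>R+1$, this proves absolute convergence.

Fix a large number $L$, and suppose first that $P_1^{1/L}\le P_2\le P_1^L$. By symmetry we may assume that $Y_2\le Y_1$. Let $S^*(\alpha)$ be $S(\alpha)$ with the terms $y\in Z_2$ omitted. Then
\[
S^*(\alpha)=S(\alpha)+O(Y_2^{-A})\lesssim\Lambda^{-A},\qquad S^*(\alpha)\ll M(\alpha).
\]
Bounding the contribution of $x\in Z_1$ trivially, we have
\[
P_1^{-\nu_1}P_2^{-\nu_2}N_U(P_1,P_2)=(Y_1Y_2)^R\int S^*(\alpha)\,d\alpha+O(Y_1^{2R-A}).
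\]
Put $Q=\min\{P_1,P_2\}^{1/(2R+4)}$. By \eqref{tail} with $\lambda=Y_2^{-A}$, the range $\Delta>Y_2$ contributes $\lesssim Y_2^{G-A(1-\theta)}$. By \eqref{arcs} and a dyadic decomposition, the range $Q<\Delta\le Y_2$ contributes $\lesssim Q^{R+1-A}$. Both exponents are negative. By \eqref{app} and \eqref{local}, the range $\Delta\le Q$ contributes $\sigma+O(Q^{-\delta})$. The factors $(P_1P_2)^\eps$ are harmless because $L$ is fixed, so the formula follows.

Suppose next that $P_1\ge P_2^L$. If $L$ is large enough, summing Lemma \ref{onefibre} over $y$ gives
\[
P_1^{-\nu_1}N_U(P_1,P_2)=\sum_{|y|\le P_2,\ y\notin Z_2}c(y)+O(1).
\]
As in \cite[section 8]{Sch}, we evaluate the sum by comparing with the first case at $P_1=P_2^L$. It equals $\sigma P_2^{\nu_2}+O(P_2^{\nu_2-\delta})$, as required. The case $P_2\ge P_1^L$ is symmetric.
\end{proof}

\section{Passage to the anticanonical height}

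We use Schindler's form of the hyperbola method of Blomer and Br\"udern \cite{BB}.

\begin{theorem}[{\cite[Theorem 9.1]{Sch}}]\label{hyper}
Let $h$ be a non-negative function on pairs of positive integers, and let $\nu_1,\nu_2,\delta,\tau,K$ be positive. Suppose that
\[
\sum_{l\le L}\sum_{m\le M}h(l,m)=L^{\nu_1}M^{\nu_2}\bigl(\sigma+O(\min\{L,M\}^{-\delta})\bigr)\qquad(L,M\ge1).
\]
Suppose also that $\sum_{l\le L}h(l,m)=c_1(m)L^{\nu_1}+O(m^KL^{\nu_1-\delta})$ uniformly for $m\le L^\tau$, with $c_1(m)\ge0$, and that the symmetric formula holds. Then there are $C'\in\R$ and $\delta'>0$ such that
\[
\Upsilon(P):=\sum_{l^{\nu_1}m^{\nu_2}\le P}h(l,m)=\sigma P\log P+C'P+O(P^{1-\delta'}).
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{count}]
Let $h(l,m)$ count the integer zeros of $F$ with $|x|=l$, $|y|=m$, $x\notin Z_1$ and $y\notin Z_2$. The first hypothesis of Theorem \ref{hyper} is Lemma \ref{boxes}; when $\min\{L,M\}<2$ it follows by monotonicity. The second follows, for small $\tau$, by summing Lemma \ref{onefibre} over $|y|=m$ or $|x|=l$.

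The sets $Z_i$ are cones, and each rational point has four primitive representatives. M\"obius inversion therefore gives
\[
N_{U,H}(P)=\frac14\sum_{e_1^{\nu_1}e_2^{\nu_2}\le P}\mu(e_1)\mu(e_2)\,\Upsilon\bigl(Pe_1^{-\nu_1}e_2^{-\nu_2}\bigr).
\]
Insert the formula for $\Upsilon$, in which we may take $\delta'<1/3$. Since $\nu_i\ge2$, the error terms sum to $O(P^{1-\delta'})$, and the sums in the main terms can be completed with the same error. The coefficient of $P\log P$ is then $\sigma/(4\zeta(\nu_1)\zeta(\nu_2))$, and \eqref{main} follows.
\end{proof}

\end{document}
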